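\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcounter{paragraphcount}[section]
\newcommand{\titledparagraph}[1]{\bigskip\noindent\refstepcounter{paragraphcount}\textbf{\thesection.\theparagraphcount.\ #1}}
\newcommand{\step}[2]{\medskip\textit{Step #1. #2}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathrm{Ex}}
\newcommand{\MW}{\mathrm{MW}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\diff}{\mathrm{Diff}}
\newcommand{\homeo}{\mathrm{Homeo}}
\newcommand{\id}{\mathrm{id}}

\title{Exotic Diffeomorphisms of Infinite Order on Irreducible 4-Manifolds}
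\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A diffeomorphism is exotic if it is isotopic to the identity topologically but not smoothly. We construct exotic diffeomorphisms of infinite order on closed irreducible $4$-manifolds. Every elliptic surface with a section, base of genus $g\ge 1$ and Euler characteristic at least $24$ is homeomorphic to infinitely many irreducible symplectic manifolds on which exotic symplectomorphisms generate a copy of $\Z^g$. Free abelian groups of every finite rank occur within a single homeomorphism type with fundamental group $\Z$. The diffeomorphisms are products of two twists along parallel $3$-tori, modeled on translations in the smooth Mordell--Weil group and separated by a knot surgery. We detect them by showing that, when $b^+\ge 3$, the first Chern class cannot twist along a loop of symplectic forms.
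\end{abstract}

\section{Introduction}

The \textit{exotic mapping class group} of a closed smooth $4$-manifold $X$ is
\[
    \Ex(X):=\ker\big(\pi_0\diff(X)\to\pi_0\homeo(X)\big).
\]
For an elliptic fibration $\pi\colon M\to B$, the smooth Mordell--Weil group $\MW(\pi)$ of fiberwise translations acts faithfully on $H^2(M)$, by work of Farb--Looijenga \cite{FL} and Morariu \cite{Mor}. In particular, it meets $\Ex(M)$ trivially. Our main theorem says that, after a change of smooth structure, diffeomorphisms of a very similar shape generate a large subgroup of $\Ex$. The terminology is explained below.

\begin{theorem}\label{thm:elliptic}
Let $\pi\colon M\to B$ be an elliptic fibration over a closed curve of genus $g\ge 1$, with $\chi(M)\ge 24$. There are infinitely many pairwise non-diffeomorphic irreducible symplectic $4$-manifolds $X$, each homeomorphic to $M$, such that $\Ex(X)$ contains a subgroup isomorphic to $\Z^g$. This subgroup is generated by symplectomorphisms.
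\end{theorem}

To our knowledge, these are the first exotic diffeomorphisms of infinite order on closed irreducible $4$-manifolds. The same method works with the smallest infinite fundamental group, and there the rank is unbounded.

\begin{theorem}[\textbf{Arbitrary rank}]\label{thm:cyclic}
There is a closed $4$-manifold $M_0$ with $\pi_1(M_0)\cong\Z$ such that, for every $k\ge 1$, some irreducible symplectic $4$-manifold $X$ homeomorphic to $M_0$ has a subgroup $\Z^k\subset\Ex(X)$.
\end{theorem}

Our obstruction lives in $H^1(X)$, so it says nothing about simply connected manifolds. We also do not decide whether $\Ex(M)$ is nontrivial for the complex surface $M$ itself.

\titledparagraph{Main Objects.}
An \textit{elliptic fibration} is a relatively minimal holomorphic genus one fibration $\pi\colon M\to B$ of a compact complex surface, with a smooth section and at least one critical point. Its Euler characteristic is $12n$ for some $n\ge1$. A closed smooth $4$-manifold is \textit{irreducible} if, in every smooth connected sum decomposition, one summand is a homotopy sphere.

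A \textit{slab} in a $4$-manifold is an embedded copy of $T^3\times[0,1]$. A vector $v\in\Z^3$ determines a \textit{twist} along any level $T^3\times\{s\}$: as we cross a thin collar of this level, we translate $T^3$ once around $v$. Let $t_-$ and $t_+$ be such twists near the two ends of the slab. They are isotopic, since one can be slid to the other. Now perform Fintushel--Stern knot surgery on a $2$-torus in the middle of the slab. The diffeomorphism
\[
    f=t_-\,t_+^{-1}
\]
is still defined, but the surgery blocks the isotopy. All of our examples have this form.

An elliptic fibration has a slab over every annulus in $B$ with trivial monodromy. If $v$ is tangent to the fibers, then $t_-$ and $t_+$ are translations representing the same element of $\MW(\pi)$. Twists of this kind give Theorem \ref{thm:cyclic}. If $v$ points around the annulus, then $t_\pm$ are lifts of Dehn twists of $B$. Twists of this kind give Theorem \ref{thm:elliptic}.

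\begin{ex}[\textbf{Pushing a trefoil around a loop}]
Let $M$ be an elliptic surface with $\chi(M)=24$ over a torus, and let $F$ be a fiber. Let $X$ be the result of knot surgery on $F$ with the trefoil. Pushing the surgered fiber around a nonseparating simple loop in the base, along which the monodromy is trivial, gives a symplectomorphism $f$ of $X$. It is topologically isotopic to the identity. The canonical class of $X$ is dual to four fibers, two of which come from the knot. Only these two travel around the loop, and we will see that no smooth isotopy can undo this motion.
\end{ex}

\titledparagraph{Proof Strategy.}
The only gauge theory we need is contained in the following statement.

\begin{theorem}[\textbf{Loops of symplectic forms}]\label{thm:loops}
Let $X$ be a closed oriented $4$-manifold with $b^+(X)\ge 3$, and let $(\omega_\theta)_{\theta\in S^1}$ be a smooth loop of symplectic forms inducing the orientation. Then the first Chern class of the symplectic vector bundle $(TX,\omega_\theta)$ over $X\times S^1$ is pulled back from $X$.
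\end{theorem}

\step{1}{Compute a Chern class.} The mapping torus of $f$ carries a symplectic form on each fiber. Proposition \ref{prop:chern} computes its vertical first Chern class. The answer contains a term which records the $3$-cycle swept out by the surgered torus.

\step{2}{Rule out a smooth isotopy.} If a power of $f$ were smoothly trivial, its mapping torus would be $X\times S^1$. We show that the extra term survives in every such trivialization, contradicting Theorem \ref{thm:loops}.

\step{3}{Construct a topological isotopy.} Inside a simply connected piece, a knot surgery can be undone by a homeomorphism. In the elliptic case we undo it from either side of the slab, and show that the two homeomorphisms are isotopic. In the case $\pi_1\cong\Z$, the entire slab lies in a simply connected piece.

\titledparagraph{Related Work.}
Ruberman \cite{Rub} constructed the first exotic diffeomorphisms. His examples have infinite order, but the manifolds are nontrivial connected sums. For manifolds with boundary, twists along Seifert manifolds give examples of infinite order \cite{KLMM24,KPT}. Baraglia and Konno \cite{BK} found the first closed irreducible examples, and further ones are due to Konno--Lin--Mukherjee--Mu\~noz-Ech\'aniz \cite{KLMM25} and You--Zhang \cite{YZ}. Those manifolds are simply connected. The obstructions in \cite{BK,KLMM25} take values in $\Z/2$, so they do not detect infinite order.

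The proof of Theorem \ref{thm:loops} applies Taubes's perturbation \cite{Tau94,Tau95} in families, an idea due to Kronheimer \cite{Kro}. Evaluating a family moduli space on loops in $X$ also appears in work of Qiu \cite{Qiu}. For Theorem \ref{thm:cyclic} we use several symplectic forms on one manifold, which differ in the signs they give to the surgered tori. This device comes from McMullen--Taubes \cite{MT} and Smith \cite{Smi}. The map $t_-t_+^{-1}$ and its invariant are analogs of a bounding pair map of a surface and its Chillingworth class \cite{Joh}.

\titledparagraph{Outline.}
Section \ref{sec:background} states the results we quote. Section \ref{sec:loops} proves Theorem \ref{thm:loops}. Section \ref{sec:slab} analyzes twists in a slab, and Section \ref{sec:undo} undoes a knot surgery topologically. Theorems \ref{thm:elliptic} and \ref{thm:cyclic} are proved in Section \ref{sec:proofs}.

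\section{Background}\label{sec:background}

\noindent\textbf{Notation and Conventions:}
Coefficients are in $\Z$ by default, and $\PD$ denotes Poincar\'e duality. We put $T^k=\R^k/\Z^k$ and $S^1=\R/\Z$, and write $d\theta$ for the generator of $H^1(S^1)$. The mapping torus of $f\in\diff(X)$ is
\[
    X_f:=X\times[0,1]/(p,1)\sim(f(p),0).
\]
A \textit{fiberwise symplectic form} on $X_f$ is a smooth family of symplectic forms on the fibers, inducing their orientation. We impose no condition on the cohomology classes of these forms. We write $c_1(X_f)\in H^2(X_f)$ for the first Chern class of the vertical tangent bundle. Paths are tacitly reparametrized to be stationary near their endpoints.

\subsection{Elliptic Surfaces as Fiber Sums}
Let $V$ be the complement of an open tubular neighborhood of a smooth fiber in a rational elliptic surface $E(1)$ with twelve nodal fibers. Then $V$ fibers over a disk and $\partial V=T^3$. The vanishing cycles generate the fundamental group of a fiber, so $V$ is simply connected. Its intersection form is even, because $H_2(V)$ is orthogonal to the canonical class of $E(1)$.

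\begin{proposition}[{\cite{Mat}, \cite{Gom}, \cite[\S 8.3]{GS}}]\label{prop:model}
Let $\pi\colon M\to B$ be an elliptic fibration with $\chi(M)=12n$ over a curve of genus $g$. Then $M$ is diffeomorphic to the manifold obtained from $T^2\times B$ by choosing disjoint disks $\Delta_1,\dots,\Delta_n\subset B$ and replacing each $T^2\times\Delta_i$ by a copy of $V$. This manifold is a symplectic sum, and its symplectic form is a product away from the disks $\Delta_i$. The fiber class $[F]$ is primitive, and
\[
    c_1(M)=-(2g-2+n)\,\PD[F],\qquad b^+(M)=2g+2n-1 .
\]
\end{proposition}

\subsection{Knot Surgery}\label{subsec:knot}
We use knot surgery \cite{FS} only for fibered knots. Let $K\subset S^3$ be a fibered knot of genus $h\ge1$, with fiber $\Sigma$. Identify a collar of $\partial\Sigma$ with a collar of $\partial D^2$. Choose an area form on $\Sigma$ which is standard on this collar, and an area-preserving representative $\mu$ of the monodromy which is the identity on the collar.

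Let $N=T\times D^2$, where $T=\R^2/\Z^2$. Let $N_K\to T$ be the flat $\Sigma$-bundle with monodromies $\id$ and $\mu$ along the two coordinate circles. Then $N_K$ is the product of a circle with the exterior of $K$, and it agrees with $N$ near the boundary. If $N$ lies in the interior of a $4$-manifold $Y$, \textit{knot surgery} produces
\[
    Y_K:=(Y-\operatorname{int}N)\cup N_K .
\]
Crushing the complement of the collar in $\Sigma$ to the center of $D^2$ gives a map $c\colon N_K\to N$. We extend it by the identity to the \textit{collapse map} $c\colon Y_K\to Y$.

\begin{lemma}\label{lem:collapse}
The collapse map induces an isomorphism on homology. If $T'=T\times\{\mathrm{pt}\}\subset\partial N$, it also induces an isomorphism
\[
    \pi_1(Y_K)/\langle\!\langle\pi_1(T')\rangle\!\rangle\cong\pi_1(Y)/\langle\!\langle\pi_1(T')\rangle\!\rangle .
\]
\end{lemma}
\begin{proof}
A knot exterior is a homology circle, so $c\colon N_K\to N$ is a homology isomorphism. The first claim follows by Mayer--Vietoris. A knot group is normally generated by a meridian, so $\pi_1(T')$ normally generates both $\pi_1(N_K)$ and $\pi_1(N)$. The second claim follows by van Kampen's theorem.
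\end{proof}

If $T$ is a symplectic torus in a closed symplectic manifold $Y$, then $Y_K$ is a symplectic sum of $Y$ with a surface bundle over $T$ whose fiber has genus $h$ \cite{FS}.

\subsection{Homeomorphisms of Simply Connected 4-Manifolds}
Let $W_0,W_1$ be compact $4$-manifolds, and let $a,b\colon(W_0,\partial W_0)\to(W_1,\partial W_1)$ agree on $\partial W_0$. Their \textit{difference} is the homomorphism
\[
    d(a,b)\colon H_2(W_0,\partial W_0)\to H_2(W_1),\qquad [\xi]\mapsto[a(\xi)-b(\xi)] .
\]
The \textit{variation} of a self-map $a$ fixing the boundary pointwise is $d(a,\id)$. We need the following special cases of two classification theorems.

\begin{theorem}[{Boyer \cite[Theorem 0.7, Proposition 0.8]{Boy}}]\label{thm:boyer}
Let $W_0,W_1$ be compact, smooth, oriented, simply connected $4$-manifolds with the same connected boundary. Let $c\colon W_0\to W_1$ be a homology isomorphism which is the identity on the boundary. If $W_0\cup-W_1$ has even intersection form, then there is a homeomorphism $H\colon W_0\to W_1$ which is the identity on the boundary and satisfies $H_*=c_*$ on $H_2(W_0)$.
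\end{theorem}

\begin{theorem}[{Orson--Powell \cite[Theorem A]{OP}}]\label{thm:OP}
Let $W$ be a compact, oriented, simply connected $4$-manifold with nonempty boundary. Consider the group of homeomorphisms of $W$ which fix $\partial W$ pointwise and have zero variation, modulo isotopy relative to $\partial W$. This group is $H^1(W,\partial W;\Z/2)$ if $W$ is spin, and is trivial otherwise. In particular, it has exponent at most $2$, and it is trivial if $\partial W$ is connected.
\end{theorem}

\subsection{Irreducibility}
\begin{theorem}\label{thm:irreducible}
\leavevmode
\begin{enumerate}[$(i)$]
\item \textup{(Usher \cite{Ush})} Consider a symplectic sum of two closed $4$-manifolds along surfaces of positive genus. If neither summand is an $S^2$-bundle, and neither contains a symplectic $(-1)$-sphere disjoint from the surface, then the sum is minimal.
\item \textup{(Hamilton--Kotschick \cite{HK})} A closed minimal symplectic $4$-manifold with residually finite fundamental group is irreducible.
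\end{enumerate}
\end{theorem}

Aspherical manifolds and $V$ contain no $(-1)$-spheres, and minimality is preserved under deformation of the symplectic form. So by $(i)$, if we start with an aspherical symplectic manifold and repeatedly sum with $E(1)$ or perform fibered knot surgery along symplectic tori, the result carries a minimal symplectic form.

\section{Loops of Symplectic Forms}\label{sec:loops}

The Seiberg--Witten equations for a spin$^c$ structure on $X$ depend on a \textit{parameter}, consisting of a metric and a self-dual $2$-form. The space of parameters is contractible. A solution is a pair consisting of a unitary connection on the determinant line bundle and a spinor. The parameters which admit reducible solutions have codimension $b^+(X)$.

A symplectic form $\omega$ with a compatible almost complex structure $J$ determines a metric and a canonical spin$^c$ structure. Its determinant line bundle is $\det_{\mathbb C}TX$, which carries a canonical connection $A(\omega,J)$. The expected dimension of the moduli space is zero.

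\begin{theorem}[Taubes \cite{Tau94,Tau95}; see also \cite{HT}]\label{thm:taubes}
There are parameters $P(\omega,J,r)$, depending smoothly on $\omega$, $J$ and $r>0$, with the following property. For all sufficiently large $r$, the equations for the canonical spin$^c$ structure have exactly one solution up to gauge. This solution is irreducible and nondegenerate, and its connection is $A(\omega,J)$.
\end{theorem}

The lower bound on $r$ comes from pointwise bounds on the almost K\"ahler structure, so it is uniform over a compact family of pairs $(\omega,J)$. This is the form in which the theorem is used in \cite{Kro}.

\begin{proof}[Proof of Theorem \ref{thm:loops}]
Choose a loop of compatible almost complex structures $J_\theta$. Let $L\to X\times S^1$ be the determinant line bundle of $(TX,J_\theta)$, and put $A_\theta=A(\omega_\theta,J_\theta)$. We have
\[
    H^2(X\times S^1)=H^2(X)\oplus\big(H^1(X)\smile d\theta\big).
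\]
So it suffices to show that $c_1(L)$ vanishes on $\ell\times S^1$ for every smooth loop $\ell\subset X$.

\step{1}{The moduli space over the loop is a circle.}
By continuity, the canonical spin$^c$ structures of the forms $\omega_\theta$ all lie in one isomorphism class $\mathfrak s$. Fix $r$ so large that Theorem \ref{thm:taubes} applies for every $\theta$. The moduli space of $\mathfrak s$ over the loop of parameters $P(\omega_\theta,J_\theta,r)$ is then cut out transversely and projects bijectively to $S^1$. Its point over $\theta$ is represented by a solution with connection $A_\theta$.

\step{2}{This circle bounds.}
Extend the loop to a generic disk of parameters. Since $b^+(X)\ge3$, there are no reducible solutions over this disk. By the standard transversality, compactness and orientation theorems, the moduli space $\mathcal M$ of $\mathfrak s$ over the disk is a compact orientable surface. Its boundary is the circle from Step 1.

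\step{3}{Take holonomies.}
Sending a solution to the holonomy of its connection along $\ell$ defines a continuous map
\[
    \mathrm{hol}_\ell\colon\mathcal M\to U(1).
\]
Holonomy is invariant under isomorphisms of line bundles with connection. So this map is gauge invariant, and its value at the boundary point over $\theta$ is the holonomy of $A_\theta$, however we identify the canonical spin$^c$ structure of $\omega_\theta$ with $\mathfrak s$. The degree of $\theta\mapsto\mathrm{hol}_\ell(A_\theta)$ is $\pm\langle c_1(L),[\ell\times S^1]\rangle$. This degree is zero, because the map extends over $\mathcal M$.
\end{proof}

\begin{corollary}\label{cor:trivial}
Let $b^+(X)\ge3$ and let $f\in\diff(X)$ be smoothly isotopic to the identity. Fix an isomorphism of smooth bundles $\Phi\colon X\times S^1\to X_f$. For every fiberwise symplectic form on $X_f$, the class $\Phi^*c_1(X_f)$ is pulled back from $X$.
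\end{corollary}
\begin{proof}
Pulling back the fiberwise form by $\Phi$ gives a loop of symplectic forms on $X$.
\end{proof}

\section{Twists in a Slab}\label{sec:slab}

\subsection{Definition of the Twists}
Let $Q=T^3\times[0,1]$, with coordinates $(x,y,z,s)$ and the orientation $dx\wedge dy\wedge dz\wedge ds$. Fix a homomorphism $w\colon T^3\to\R/\Z$ which is onto and has connected kernel. We use the same letter for the induced map $\Z^3\to\Z$. Put
\[
    T:=\ker(w)\times\{\tfrac12\}\subset Q .
\]
Choose a splitting $T^3=T\times\R/\Z$ and a basis of $\pi_1(T)$. Let $N=T\times D^2$, where $D^2$ is a small disk in the $(w,s)$-coordinates contained in $\{\frac13<s<\frac23\}$. We co-orient $T$ by $dw\wedge ds$.

Let $\beta(s)$ be a bump function of integral $1$, supported near $s=\frac12$. If $Q$ is embedded in a closed oriented $4$-manifold $M$, then $\beta(s)\,dw\wedge ds$ represents $\PD[T]$. We put
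\[
    u:=[\beta(s)\,ds]\in H^1(M).
\]
This class is dual to a level $3$-torus of $Q$.

Choose smooth functions $\varphi_\pm\colon[0,1]\to[0,1]$ which equal $0$ near $0$ and $1$ near $1$, with $\varphi_-=1$ on $[\frac14,1]$ and $\varphi_+=0$ on $[0,\frac34]$. For $v\in\Z^3$, define
\[
    t_\pm(p,s):=(p+\varphi_\pm(s)v,\ s),\qquad f:=t_-\,t_+^{-1}.
\]
The twist $t_-$ is supported in $\{s\le\frac14\}$ and $t_+$ is supported in $\{s\ge\frac34\}$. Hence $t_\pm$ and $f$ also define diffeomorphisms of $Q_K$, which we denote by the same letters. They commute with the collapse map. With $\varphi=\varphi_--\varphi_+$, the formula
\begin{equation}\label{eq:isotopy}
    \psi_\theta(p,s):=(p+\theta\varphi(s)v,\ s)
\end{equation}
defines an isotopy of $Q$ from $\id$ to $f$, relative to the boundary. It moves $N$, so it does not define an isotopy of $Q_K$.

\begin{lemma}\label{lem:slab}
The diffeomorphism $f$ of $Q_K$ has zero variation. The group $\pi_1(Q_K)$ is normally generated by the image of $\pi_1(T^3\times\{0\})$.
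\end{lemma}
\begin{proof}
The variation of $f$ on $Q$ is zero by \eqref{eq:isotopy}. The collapse map commutes with $f$ and is an isomorphism on absolute and relative homology, so the same holds on $Q_K$. The torus $T'$ of Lemma \ref{lem:collapse} can be homotoped into $T^3\times\{0\}$ outside $\operatorname{int}N$. By that lemma, the quotient of $\pi_1(Q_K)$ by $\pi_1(T^3\times\{0\})$ equals the corresponding quotient of $\pi_1(Q)$, which is trivial.
\end{proof}

\subsection{The Chern Class of the Mapping Torus}
Let $M$ be a closed oriented $4$-manifold containing slabs $Q_1,\dots,Q_k$ with disjoint interiors. Choose data $w_j,T_j,N_j,u_j,v_j$ in $Q_j$ as above, and a fibered knot $K_j$ of genus $h_j$. Let $X$ be the result of all $k$ knot surgeries, with collapse map $c\colon X\to M$. We obtain commuting diffeomorphisms $f_1,\dots,f_k$ of both $M$ and $X$.

Call a symplectic form $\omega$ on $M$ \textit{adapted} if it induces the orientation, has constant coefficients on each slab, and is nonzero on each $T_j$. Let $\varepsilon_j(\omega)=\pm1$ be the sign of $\omega\wedge dw_j\wedge ds$ on $Q_j$.

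\begin{proposition}[\textbf{Chern class formula}]\label{prop:chern}
Let $f=f_1^{m_1}\cdots f_k^{m_k}$. There is a map $C\colon X_f\to M\times S^1$ over $S^1$ with the following properties.
\begin{enumerate}[$(i)$]
\item $C$ induces an isomorphism on cohomology. It equals $c$ on the fiber over $0$, and it is the identity on $(M-\bigcup_j Q_j)\times S^1$.
\item Every adapted form $\omega$ determines a fiberwise symplectic form on $X_f$ with
\[
    c_1(X_f)=C^*\Big(c_1(M,\omega)-2\sum_{j}\varepsilon_j(\omega)\,h_j\,\tau_j\Big),
    \qquad
    \tau_j:=\PD[T_j]+m_j\,w_j(v_j)\,u_j\smile d\theta .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\step{1}{Construct $C$.}
Let $\psi_\theta$ be the isotopy of $M$ given on $Q_j$ by \eqref{eq:isotopy} with $v=m_jv_j$, and by the identity elsewhere. Since $\psi_1=f$, the formula $\Psi(p,\theta)=(\psi_\theta(p),\theta)$ defines a bundle isomorphism $\Psi\colon M_f\to M\times S^1$.

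The map $f$ is the identity on each $N_j$, so $M_f$ contains $N_j\times S^1$. We obtain $X_f$ by replacing each of these pieces with $N_{K_j}\times S^1$. Let $C$ be the fiberwise collapse map $X_f\to M_f$, followed by $\Psi$. Then $(i)$ follows from Lemma \ref{lem:collapse} and the Wang sequence.

\step{2}{Construct the fiberwise form.}
The forms $\psi_\theta^*\omega$ define a fiberwise symplectic form on $M_f$, whose Chern class is $\Psi^*c_1(M,\omega)$. On the middle third of each slab, $\psi_\theta$ is a translation. So $\psi_\theta^*\omega=\omega$ there.

The $\omega$-orthogonal complement of $T_j$ is a translation-invariant plane field. It defines a tubular neighborhood of $T_j$, with the same framing as $N_j$, on which $\omega$ is the sum of constant area forms on $T_j$ and on $D^2$. The two tubular neighborhoods are related by an ambient isotopy supported in the middle third of $Q_j$. This isotopy commutes with $f$, so it induces an isotopy of $M_f$. After pulling back by it, we may assume that the fiberwise form on $N_j\times S^1$ is such a sum, independent of $\theta$. The Chern class is unchanged.

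The area form on $D^2$ extends from the collar to an area form on $\Sigma$ which is preserved by the monodromy of $K_j$. Adding the area form of $T_j$ gives a symplectic form on $N_{K_j}$ which agrees with that of $N_j$ near the boundary. This defines the fiberwise form on $X_f$.

\step{3}{Compute the contribution of one surgery.}
We drop the index $j$. The tangent bundle of $N=T\times D^2$ has a translation-invariant symplectic trivialization. Restricting it to $\partial N=\partial N_K$ defines a relative first Chern class in $H^2(N_K,\partial N_K)$. This group is infinite cyclic, generated by $c^*U$, where $U$ is the Thom class of $T$. So it suffices to evaluate the relative class on a fiber $\Sigma$ of $N_K\to T$.

The tangent bundle of $N_K$ is the symplectic direct sum of the tangent bundle along the fibers and the pullback of the trivial tangent bundle of $T$. Give $\Sigma$ its symplectic orientation. The value of the relative class is then the Euler number of $T\Sigma$ relative to a trivialization which extends over $D^2$, namely
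\[
    \chi(\Sigma)-\chi(D^2)=-2h .
\]
The symplectic orientation of $D^2$ is $\varepsilon(\omega)$ times the co-orientation of $T$. Hence the relative class is $-2h\,\varepsilon(\omega)\,c^*U$.

On $N_j\times S^1$ and $N_{K_j}\times S^1$ everything is independent of $\theta$, and elsewhere the two vertical tangent bundles agree. Therefore
\[
    c_1(X_f)=C^*\Big(c_1(M,\omega)-2\sum_j\varepsilon_j(\omega)\,h_j\,\PD[\Psi(T_j\times S^1)]\Big).
\]

\step{4}{Identify the moving torus.}
The submanifold $\Psi(T_j\times S^1)\subset Q_j\times S^1$ is defined by the equations $s=\frac12$ and $w_j=m_jw_j(v_j)\,\theta$. Its Poincar\'e dual is represented by
\[
    \beta(s)\,\big(dw_j-m_jw_j(v_j)\,d\theta\big)\wedge ds
    =\beta(s)\,dw_j\wedge ds+m_jw_j(v_j)\,\beta(s)\,ds\wedge d\theta ,
\]
whose class is $\tau_j$. This identity holds integrally, since it holds in the torsion-free group $H^2(Q_j\times S^1,\partial Q_j\times S^1)$.
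\end{proof}

\section{Undoing a Knot Surgery Topologically}\label{sec:undo}

Let $V_K$ be the result of knot surgery on a smooth fiber in the interior of $V$. It is well known that $V_K$ is homeomorphic to $V$. We need a homeomorphism which agrees with the collapse map on relative cycles.

\begin{lemma}\label{lem:undo}
There is a homeomorphism $H\colon V_K\to V$ which is the identity on the boundary and satisfies $d(H,c)=0$.
\end{lemma}
\begin{proof}
\step{1}{Apply Boyer's theorem.}
The vanishing cycles kill the fundamental group of a smooth fiber in $V-\operatorname{int}N$. By Lemma \ref{lem:collapse}, $V_K$ is simply connected. The map $c\cup\id$ identifies the intersection form of $V_K\cup-V$ with that of the double $V\cup-V$. This form is even, since $V$ is spin. Theorem \ref{thm:boyer} gives a homeomorphism $H$, equal to the identity on the boundary, with $H_*=c_*$ on $H_2(V_K)$. By duality, $H_*=c_*$ on $H_2(V_K,\partial V_K)$ as well.

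\step{2}{The difference is an alternating form on $H_1(T^3)$.}
For $W=V$ and for $W=V_K$, simple connectivity gives an exact sequence
\[
    0\to H_2(T^3)\to H_2(W)\to H_2(W,\partial W)\to H_1(T^3)\to 0 .
\]
By Step 1, $d(H,c)$ vanishes on the image of $H_2(V_K)$, and its values map to zero in $H_2(V,\partial V)$. So it is induced by a homomorphism $\bar d\colon H_1(T^3)\to H_2(T^3)$.

Given $a\in H_1(T^3)$, choose a class $\xi\in H_2(V_K\cup-V)$ which meets $T^3$ in $a$. The images of $\xi$ under $H\cup\id$ and $c\cup\id$ have the same square. They differ by $\bar d(a)$, which has square zero and pairs with either image as $\pm\,a\cdot\bar d(a)$. Hence $a\cdot\bar d(a)=0$.

\step{3}{Correct $H$ by a twist.}
Every alternating form on $\Z^3$ is given by the determinant with a fixed vector. So there is $v\in H_1(T^3)$ such that $\bar d(a)$ is the Pontryagin product of $a$ and $v$, for all $a$. Up to an overall sign, this is also the variation of the twist by $v$ in a collar of $\partial V$. Composing $H$ with this twist or its inverse makes the difference zero.
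\end{proof}

\section{Proofs of the Main Theorems}\label{sec:proofs}

\subsection{Manifolds Homeomorphic to Elliptic Surfaces}
We use the model for $M$ from Proposition \ref{prop:model}, where now $n\ge2$. Choose disjoint annuli $A_1,\dots,A_g\subset B$ which avoid the disks $\Delta_i$ and have connected complement. Give $A_j$ coordinates $(z,s)\in\R/\Z\times[0,1]$ in which the area form is constant, and let $(x,y)$ be the coordinates of the fiber. Then $Q_j=T^2\times A_j$ is a slab. Take
\[
    w_j=z,\qquad v_j=(0,0,1).
\]
The torus $T_j$ is a fiber, and $N_j=T^2\times E_j$ for a small disk $E_j\subset A_j$. The symplectic form of $M$ is adapted, with every $\varepsilon_j=1$.

Choose nontrivial fibered knots $K_1,\dots,K_g$, and define $X$ and $f_1,\dots,f_g$ as in Section \ref{sec:slab}. Each $f_j$ is a symplectomorphism of $X$, since $(z,s)\mapsto(z+\varphi(s),s)$ preserves area and $f_j$ is the identity near the surgeries.

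\begin{proposition}\label{prop:top}
The manifold $X$ is homeomorphic to $M$, and each $f_j$ is topologically isotopic to the identity.
\end{proposition}
\begin{proof}
Fix $j$. Let $Y$ be the manifold obtained by performing all the surgeries except the $j$-th, so that $X=Y_{K_j}$. In this proof, $c$ is the collapse map $X\to Y$ and $t_\pm$ are the two twists in $Q_j$.

\step{1}{Undo the surgery from either side.}
Join $E_j$ to $\Delta_1$ by an arc which leaves $A_j$ through $\{s=1\}$ and avoids $\{s\le\frac14\}$. Join $E_j$ to $\Delta_2$ by an arc which leaves $A_j$ through $\{s=0\}$ and avoids $\{s\ge\frac34\}$. Since the complement of the annuli is connected, we can take these arcs to be disjoint, and to avoid the other annuli and the other disks $\Delta_i$.

For $i=1,2$, let $D_i$ be a thin regular neighborhood of the union of $E_j$, $\Delta_i$ and the arc between them. The part of $Y$ over the disk $D_i$ is a copy of $V$, and the part of $X$ over $D_i$ is $V_{K_j}$. Extending the map of Lemma \ref{lem:undo} by the identity gives homeomorphisms
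\[
    H_1,H_2\colon X\to Y .
\]
In particular $X$ is homeomorphic to $Y$. Repeating this construction for the remaining surgeries shows that $X$ is homeomorphic to $M$.

\step{2}{$H_1$ and $H_2$ are isotopic.}
The union $D_1\cup D_2$ lies in a slightly larger disk $D$ which meets no other $\Delta_i$ and no other $E_l$. The part $W$ of $Y$ over $D$ is simply connected, with boundary $T^3$. The homeomorphism $H_2H_1^{-1}$ is supported in $W$.

By excision and Lemma \ref{lem:undo}, the differences $d(H_i,c)$ vanish as maps $H_2(W_{K_j},\partial W_{K_j})\to H_2(W)$. Hence $d(H_2,H_1)=0$, so $H_2H_1^{-1}$ has zero variation on $W$. By Theorem \ref{thm:OP}, it is isotopic to the identity.

\step{3}{Conclusion.}
The disk $D_1$ avoids the annulus supporting $t_-$, and $D_2$ avoids the annulus supporting $t_+$. Thus $H_1t_-H_1^{-1}=t_-$ and $H_2t_+H_2^{-1}=t_+$ as homeomorphisms of $Y$. Writing $\simeq$ for topological isotopy in $Y$, Step 2 gives
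\[
    H_1f_jH_1^{-1}=t_-\,\big(H_1t_+H_1^{-1}\big)^{-1}\simeq t_-\,\big(H_2t_+H_2^{-1}\big)^{-1}=t_-\,t_+^{-1}.
\]
In $Y$ the slab $Q_j$ is intact, so $t_-t_+^{-1}\simeq\id$ by \eqref{eq:isotopy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:elliptic}]
By Proposition \ref{prop:top}, the commuting symplectomorphisms $f_j$ define a homomorphism $\Z^g\to\Ex(X)$. We first show that it is injective. Suppose that $f=f_1^{m_1}\cdots f_g^{m_g}$ is smoothly isotopic to the identity. Let $\Phi\colon X\times S^1\to X_f$ be a bundle isomorphism which is the identity over $0$, and put
\[
    G:=C\circ\Phi\colon X\times S^1\to M\times S^1 .
\]

\step{1}{$G^*\alpha=c^*\alpha$ for all $\alpha\in H^1(M)$.}
We can write $G^*\alpha=c^*\alpha+\lambda\,d\theta$ with $\lambda\in\Z$. Let $e$ be the Euler class of the vertical tangent bundle of $X_f$. Since $\Phi^*e$ is pulled back from $X$,
\[
    \langle e\smile C^*\alpha,[X_f]\rangle=\pm\,\chi(X)\,\lambda=\pm\,12n\lambda .
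\]

We now compute the left side directly. The vector field $\partial/\partial x$ is defined and nonzero outside the copies of $V$. It is invariant under $f$, and it extends over each $N_{K_j}$ as a horizontal field of the flat bundle. Extend it over the copies of $V$ with nondegenerate zeros. This shows that $e$ is dual to a signed sum of circles $\{p\}\times S^1$, with $p$ in a copy of $V$. By Proposition \ref{prop:chern}$(i)$, the class $C^*\alpha$ vanishes on these circles. Hence $\lambda=0$.

\step{2}{All $m_j$ vanish.}
Since $g\ge1$, the class $\PD[F]$ is a cup product of two classes in $H^1(M)$ pulled back from $B$. By Step 1, $G^*\PD[F]=c^*\PD[F]$. Propositions \ref{prop:model} and \ref{prop:chern} now give
\[
    \Phi^*c_1(X_f)=-\Big(2g-2+n+2\sum_jh_j\Big)\,c^*\PD[F]\;-\;2\sum_j h_jm_j\;c^*u_j\smile d\theta .
\]
We have $b^+(X)=2g+2n-1\ge3$, so Corollary \ref{cor:trivial} implies $\sum_jh_jm_ju_j=0$. The classes $u_j$ are pulled back from linearly independent classes in $H^1(B)$, and $M$ has a section. So they are linearly independent, and every $m_j$ is zero.

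\step{3}{Irreducibility and diffeomorphism types.}
The manifold $X$ is obtained from the aspherical manifold $T^2\times B$ by sums with $E(1)$ and fibered knot surgeries. Its fundamental group is $\pi_1(M)\cong\pi_1(B)$, which is residually finite. By Theorem \ref{thm:irreducible}, $X$ is irreducible.

Restricting the Chern class formula to a fiber shows that $c_1(X)$ has divisibility $2g-2+n+2\sum_jh_j$. This class is a Seiberg--Witten basic class \cite{Tau94}, and a smooth manifold with $b^+>1$ has only finitely many basic classes. Letting $h_1\to\infty$ therefore produces infinitely many diffeomorphism types.
\end{proof}

\subsection{Infinite Cyclic Fundamental Group}
Give $T^4$ the coordinates $(x,y,z,s)$ and the form $\omega_0=dx\wedge dy+dz\wedge ds$. It contains the disjoint symplectic tori
\[
    F_1=\{z=0,\ s=\tfrac18\},\qquad F_2=\{z=y,\ s=\tfrac38\}.
\]
Let $M_0$ be the symplectic sum of $T^4$ with one copy of $E(1)$ along each of them. Its symplectic form, again denoted $\omega_0$, is unchanged on $T^3\times[\frac12,1]$.

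Let $W_0\subset M_0$ be the part lying over $0\le s\le\frac12$. Since $V$ is simply connected and $\pi_1(F_1),\pi_1(F_2)$ generate $\pi_1(T^3)$, van Kampen's theorem shows that $W_0$ is simply connected. Thus $\pi_1(M_0)\cong\Z$. From $\chi(M_0)=24$ and $\sigma(M_0)=-16$ we get $b^+(M_0)=4$.

\begin{proof}[Proof of Theorem \ref{thm:cyclic}]
Divide $T^3\times[\frac12,1]$ into consecutive slabs $Q_1,\dots,Q_{k+2}$. In $Q_j$ take
\[
    w_j=y-jx,\qquad v_j=(0,1,0),\qquad K_j=\text{the trefoil}.
\]
Then $w_j(v_j)=1$ and $h_j=1$. Define $X$ and $f_1,\dots,f_{k+2}$ as in Section \ref{sec:slab}. All the classes $u_j$ equal the same generator $u$ of $H^1(M_0)$. The class $\PD[T_j]$ is represented by $\beta(s)(dy-j\,dx)\wedge ds$, and its cohomology class does not depend on the slab in which $\beta$ is supported. Therefore
\begin{equation}\label{eq:relation}
    \PD[T_{j-1}]-2\,\PD[T_j]+\PD[T_{j+1}]=0\qquad(2\le j\le k+1).
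\end{equation}

\step{1}{Each $f_j^2$ is topologically isotopic to the identity.}
Cut $X$ along the $3$-torus $\{s=0\}$. The resulting manifold $W$ is obtained from $W_0$ by attaching the surgered slabs one after another. By Lemma \ref{lem:slab} and induction, $W$ is simply connected. By the same lemma and excision, $f_j$ has zero variation on $W$. Theorem \ref{thm:OP} shows that $f_j^2$ is topologically isotopic to the identity relative to $\partial W$, and hence on $X$.

\step{2}{Construct several adapted forms.}
The restriction $H^2(V;\R)\to H^2(\partial V;\R)$ is onto, because $H^3(V,\partial V)\cong H_1(V)=0$. So $dx\wedge dz$ and $dy\wedge dz$ extend from the complement of tubular neighborhoods of $F_1$ and $F_2$ to closed forms $\eta_1,\eta_2$ on $M_0$. For $t\in\{\frac12,\frac32,\dots,k+\frac52\}$, put
\[
    \omega_t:=\omega_0+\delta\,(t\eta_1-\eta_2).
\]
For small $\delta>0$, all of these forms are symplectic and deformation equivalent to $\omega_0$. On $T^3\times[\frac12,1]$ we compute
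\[
    \omega_t\wedge dw_j\wedge ds=\delta\,(j-t)\,dx\wedge dy\wedge dz\wedge ds .
\]
Thus $\omega_t$ is adapted, and $\varepsilon_j(\omega_t)$ is the sign of $j-t$.

\step{3}{The classes of $f_3,\dots,f_{k+2}$ are independent in $\pi_0\diff(X)$.}
Suppose that $f=\prod_jf_j^{m_j}$ is smoothly isotopic to the identity, where $m_1=m_2=0$. Fix a bundle isomorphism $\Phi\colon X\times S^1\to X_f$. By Proposition \ref{prop:chern} and Corollary \ref{cor:trivial}, each class
\[
    \kappa_t:=\Phi^*C^*\Big(c_1(M_0,\omega_0)-2\sum_j\operatorname{sign}(j-t)\,\tau_j\Big)
\]
is pulled back from $X$. Hence so is $\kappa_{j+1/2}-\kappa_{j-1/2}=4\,\Phi^*C^*\tau_j$, for every $j$. By \eqref{eq:relation},
\[
    \tau_{j-1}-2\tau_j+\tau_{j+1}=(m_{j-1}-2m_j+m_{j+1})\,u\smile d\theta .
\]
Four times the image of this class under $\Phi^*C^*$ is pulled back from $X$ and restricts to zero on a fiber, so it is zero. The map $\Phi^*C^*$ is injective and $u\smile d\theta$ has infinite order. It follows that $m_{j-1}-2m_j+m_{j+1}=0$ for $2\le j\le k+1$. Since $m_1=m_2=0$, all $m_j$ vanish.

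Together with Step 1, this shows that $f_3^2,\dots,f_{k+2}^2$ generate a copy of $\Z^k$ in $\Ex(X)$.

\step{4}{Identify $X$.}
Since $W$ is simply connected, $\pi_1(X)\cong\Z$. Every $T_j$ is symplectic for $\omega_{1/2}$, so $X$ is symplectic, and it is irreducible by Theorem \ref{thm:irreducible}.

The collapse map $c\colon X\to M_0$ is an isomorphism on $\pi_1$. The universal cover of $X$ is a chain of copies of $W$ glued along $3$-tori, so Lemma \ref{lem:collapse} and Mayer--Vietoris show that $c$ is an isomorphism on the homology of the universal covers. Thus $c$ is a homotopy equivalence. Closed oriented smooth $4$-manifolds with fundamental group $\Z$ and isometric equivariant intersection forms are homeomorphic \cite[Theorem 10.7A]{FQ}. Hence $X$ is homeomorphic to $M_0$.
\end{proof}

\end{document}
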